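\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BD}{\mathbb D}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}\newcommand{\CN}{\mathcal N}\newcommand{\CP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}\newcommand{\RH}{\mathrm H}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Rep}{\mathrm{Rep}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\s}{\medskip\noindent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
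\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Schneider--Stuhler duality for restrictions and projective branching laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the homological dual of the restriction of an admissible representation of a $p$-adic group to an arbitrary connected reductive subgroup. It is an explicit complex of induced Jacquet modules. We deduce that a finite length representation whose matrix coefficients are integrable over the subgroup has projective restriction. For tempered representations in the Galois and diagonal cases with simple subgroup, higher Ext-groups occur only against twists of generalized Steinberg representations, and every irreducible subrepresentation is supercuspidal or a twist of the Steinberg representation.
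\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $H\subset G$ be connected reductive groups over a $p$-adic field $F$, identified with their groups of $F$-points. Write $\Rep(H)$ for the category of smooth complex representations of $H$. The Ext-groups out of a finitely generated $X\in\Rep(H)$ are governed by its homological dual
\[\BD(X)=\mathrm{RHom}_H(X,C_c^\infty(H)).\]
For irreducible $\tau$, the dual is described by the duality theorem of Schneider--Stuhler \cite{SS} (see also \cite{BBK,NP}). It is $D(\tau)^\vee$ placed in degree $d(\tau)$. Here $D$ is the Aubert--Zelevinsky involution and $d(\tau)$ is the split rank of the center of the Levi subgroup in the cuspidal support of $\tau$.

The Ext-branching program of Prasad \cite{Pra18,Pra23} concerns instead the restriction $\pi|_H$ of an admissible $\pi\in\Rep(G)$, which is rarely admissible. Duality has been used there through an irreducible argument. In this way Nori--Prasad \cite{NP} express the irreducible subrepresentations of $\pi|_H$ by top degree Ext-groups, and Cai--Fan \cite{CF} do the same for relatively supercuspidal representations. The Ext-groups are then computed pair by pair. We address the following two questions.

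\s{\bf Q1:} Compute the homological dual of $\pi|_H$ itself.

\s{\bf Q2:} Determine $\Ext^i_H(\pi,\tau)$ for $i>0$ and \emph{all} irreducible $\tau\in\Rep(H)$. In particular, decide when $\pi|_H$ is projective, and find its non-supercuspidal irreducible subrepresentations.

\medskip
For $(\GL_{n+1},\GL_n)$, Chan--Savin \cite{CS} prove Ext-vanishing for generic representations and projectivity for square-integrable ones, and Chan \cite{Chan} classifies the projective restrictions and the irreducible subrepresentations. Chen \cite{Chen} proves Ext-vanishing for tempered representations of Gan--Gross--Prasad pairs. Yang \cite{Yang} treats discrete series and trivial $\tau$ for the linear and symplectic pairs. For $H=\GL_2$, the subrepresentations in the diagonal and Galois cases are found in \cite[Proposition 9.1]{NP} and \cite{CF22}.

We answer (Q1) for every pair $(G,H)$, spherical or not. We then apply the answer to (Q2), with no unitarity or genericity assumption on $\tau$.

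\subsection{The duality theorem}
Let $S\subset H$ be a maximal split torus with Weyl group $W$, and put $\fa=X_*(S)\otimes\BR$. Each $\lambda\in\fa$ defines parabolic subgroups
\[P_\lambda=M_\lambda N_\lambda\subset G,\qquad Q_\lambda=P_\lambda\cap H=L_\lambda N'_\lambda\subset H,\]
whose Lie algebras are the sums of the $S$-weight spaces that are non-negative on $\lambda$. Choose a finite $W$-stable set $\Psi=-\Psi$ of nonzero linear forms which spans $\fa^*$ and contains the nonzero weights of $S$ in $\mathrm{Lie}(G)$. Their kernels cut $\fa$ into a fan $\Sigma$ of relatively open cones. Let $\Sigma^+$ consist of the cones in a fixed closed Weyl chamber of $H$. The groups above depend only on the cone $C$ containing $\lambda$. For $V\in\Rep(G)$, define the \emph{relative Aubert complex}
\[\CA(V):\qquad V\longrightarrow\bigoplus_{\substack{C\in\Sigma^+\\ \dim C=1}}\Ind_{Q_C}^H V_{N_C}\longrightarrow\bigoplus_{\substack{C\in\Sigma^+\\ \dim C=2}}\Ind_{Q_C}^H V_{N_C}\longrightarrow\cdots,\]
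with $V$ in degree $0$. The functors are unnormalized, and the differentials are the natural maps with incidence signs. Note that the induction is taken in $H$ and the Jacquet modules in $G$.

\begin{thm}\label{main}
Let $\pi\in\Rep(G)$ be admissible. Then $\pi|_H$ is an increasing union of finitely generated direct summands $\pi_m$, and $\CA(\pi^\vee)$ is an increasing union of direct summands $\CA_m$, such that
\[\BD(\pi_m)\cong\CA_m\]
in the derived category of $\Rep(H)$ for every $m\geq1$.
\end{thm}

For $H=G$ semisimple, $\CA$ is the usual Aubert complex and this is the Schneider--Stuhler duality. Below, dimensions take values in $\BZ_{\geq0}\cup\{\infty\}$.

\begin{cor}\label{conseq}
Let $\pi\in\Rep(G)$ be nonzero and admissible.
\begin{enumerate}
\item The projective dimension of $\pi|_H$ is the largest $i$ with $\RH^i(\CA(\pi^\vee))\neq0$. It is also the largest $i$ with $\Ext^i_H(\pi,\tau)\ne0$ for some irreducible $\tau$.
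\item For admissible $\tau\in\Rep(H)$, the group $\Ext_H^i(\pi,\tau)$ has the same dimension as $\RH^i(\CA(\pi^\vee)\otimes^{L}_H\tau)$, and there is a spectral sequence
\[E_1^{k,-j}=\bigoplus_{\substack{C\in\Sigma^+\\ \dim C=k}}\RH_j\left(L_C,(\pi^\vee)_{N_C}\otimes\tau_{N'_C}\otimes\delta_{Q_C}^{-1}\right)\Longrightarrow\RH^{k-j}(\CA(\pi^\vee)\otimes^{L}_H\tau).\]
\item For irreducible $\tau\in\Rep(H)$,
\[\dim\Hom_H(\tau,\pi)=\dim\Hom_H\left(\RH^{d(\tau)}(\CA(\pi^\vee)),D(\tau)^\vee\right).\]
\end{enumerate}
\end{cor}

The proof uses the coefficient systems of \cite{SS}, restricted from the building of $G$ to that of $H$. The idea that Jacquet modules describe these systems at infinity comes from \cite[Chapter IV]{SS}. The idea of working over convex subsets of the building comes from Meyer--Solleveld \cite{MS}. We prove the duality over every convex polyhedral subset (Theorem \ref{poly}), and the next result needs this generality.

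\subsection{Projective restrictions}
\begin{thm}[See Theorem \ref{proj2}]\label{proj}
Let $\pi\in\Rep(G)$ have finite length. If its matrix coefficients are integrable over $H$, then $\pi|_H$ is projective in $\Rep(H)$.
\end{thm}

For a reductive subgroup $L\supset S$ of $G$, put $\varrho_L(\lambda)=\frac14\sum|\beta(\lambda)|$, where $\beta$ runs over the weights of $S$ in $\mathrm{Lie}(L)$ with multiplicity. Theorem \ref{proj} applies to
\begin{itemize}
\item all tempered $\pi$, when $\varrho_G>2\varrho_H$ on $\fa\setminus\{0\}$ (for instance $\mathrm{SO}_n\subset\GL_n$);
\item all square-integrable $\pi$, when $H$ is semisimple and $\varrho_G\geq2\varrho_H$;
\item all infinite-dimensional irreducible unitary $\pi$, when $G$ is simple and $H$ is a torus.
\end{itemize}
The inequality $\varrho_G\geq2\varrho_H$ is the temperedness condition of Benoist--Kobayashi \cite{BK}. Under it, a tempered representation can fail to be projective, and we locate the failure. For a parabolic subgroup $Q\subset H$ of corank $k(Q)$, let
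\[v_Q=C^\infty(H/Q)\Big/\sum_{Q'\supsetneq Q}C^\infty(H/Q')\]
be the generalized Steinberg representation. Thus $v_H=\BC$, and $v_Q=\St$ for $Q$ minimal.

\begin{thm}\label{temp}
Assume that $H$ is simple and $\varrho_G\geq2\varrho_H$. Let $\pi\in\Rep(G)$ be tempered of finite length and let $\tau\in\Rep(H)$ be irreducible.
\begin{enumerate}
\item $\Ext^i_H(\pi,\tau)=0$ for all $i>0$, unless $\tau\cong\omega\otimes v_Q$ for some $Q$ and some character $\omega$ of $H$.
\item $\Ext^i_H(\pi,\omega\otimes v_Q)\cong\Ext_H^{i+k(Q)}(\pi,\omega)$ for all $i>0$.
\item If $\tau$ embeds in $\pi|_H$, then $\tau$ is supercuspidal or of the form $\omega\otimes\St$.
\end{enumerate}
\end{thm}

These two theorems do not follow from the vanishing of the terms $E_1^{k,*}$ with $k>0$, which can be nonzero when $\tau$ is far from unitary. Their proof has two parts.
\begin{enumerate}
\item The quotient of $\CA(\pi^\vee)$ supported on a suitable convex part of the building at infinity is exact in positive degrees. Hence Ext-vanishing survives antidominant twists of inducing data (Theorem \ref{twist}).
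\item Every irreducible $\tau$ is such a twist of an induced representation whose matrix coefficients have no exponential growth (Proposition \ref{irr}).
\end{enumerate}

\subsection{The Galois case and the diagonal case}
In both cases $\varrho_G=2\varrho_H$.

\begin{thm}\label{galois}
Let $E/F$ be a quadratic field extension.
\begin{enumerate}
\item For $H$ semisimple, every irreducible square-integrable representation of $H(E)$ is projective over $H(F)$. The same holds for $\GL_n$ in the category with fixed central character.
\item Let $\pi$ be an irreducible tempered representation of $\GL_n(E)$. A non-supercuspidal irreducible representation $\tau$ of $\GL_n(F)$ embeds in $\pi$ if and only if $\tau=(\omega\circ\det)\otimes\St$ and $\pi=\chi_1\times\cdots\times\chi_n$, where the $\chi_i$ are distinct characters of $E^\times$ extending $\omega$. The multiplicity is then one.
\end{enumerate}
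\end{thm}

The case $\tau=\St$ of (2) is \cite[Corollary 1.3]{CF}. The new assertion is that nothing else occurs.

\begin{thm}\label{diag}
Let $H$ be simple of split rank $r$, and let $\pi_1,\pi_2,\pi_3\in\Rep(H)$ be irreducible and tempered.
\begin{enumerate}
\item $\pi_1\otimes\pi_2\otimes\pi_3$ is projective. So is $\pi_1\otimes\pi_2$ if $\pi_1$ is square-integrable.
\item For irreducible $\tau$ and $i>0$,
\[\Ext^i_H(\pi_1\otimes\pi_2,\tau)\cong\begin{cases}\Ext_H^{i+k(Q)}(\pi_1,\omega\otimes\pi_2^\vee)&\text{if }\tau\cong\omega\otimes v_Q,\\0&\text{if $\tau$ is not of this form.}\end{cases}\]
\item A non-supercuspidal irreducible $\tau$ embeds in $\pi_1\otimes\pi_2$ if and only if $\tau=\omega\otimes\St$, $d(\pi_1)=r$ and $\omega\otimes\pi_2^\vee\cong D(\pi_1)$. The multiplicity is then one.
\end{enumerate}
\end{thm}

The groups on the right in (2) are computed by Opdam--Solleveld \cite{OS} in terms of $R$-groups. So (Q2) is completely answered for tensor products of tempered representations.

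\subsection{Notations}
``Simple'' means almost $F$-simple and isotropic. Let $\varpi$ be a uniformizer of $F$ and $q$ the size of the residue field. We identify $\fa$ with $\fa^*$ by a $W$-invariant inner product. We write $I_Q^H$ for normalized induction, $\delta_Q$ for the modulus character, $\bar Q$ for the opposite of a parabolic subgroup $Q\supset S$, and $\rho_Q$ for the half sum of the roots in its unipotent radical. The derived $H$-coinvariants of $X\otimes\tau$ are denoted by $X\otimes_H^L\tau$. Orientations and incidence signs are suppressed.

\section{Preliminaries}
\subsection{Polyhedra in the building}
Let $\CB$ be the extended building of $H$, let $\BA$ be the apartment of $S$, and fix $o\in\BA$. Vectors in any apartment are identified with elements of $\fa$, up to $W$. We use the following standard facts \cite{BT}. Two facets, or a facet and a point at infinity, lie in a common apartment. The intersection of two apartments is an intersection of half-apartments, and it is fixed pointwise by an element of $H$ carrying one apartment to the other. The dominant $W$-conjugate $\kappa(y,x)$ of $x-y$ is well defined and $1$-Lipschitz in each variable.

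We say that $z$ is \emph{between} $y$ and $x$ if the three points lie in an apartment in which
\[\psi(z-y)\,\psi(x-z)\geq0\qquad\text{for all }\psi\in\Psi.\]
Since $\Psi$ contains the roots of $H$, this then holds in every apartment containing $x$ and $y$.

Put $\Delta=\bigsqcup_{C\in\Sigma^+}H/Q_C$. We write its elements as cones $c=hC$, with faces $hC'$ for the faces $C'$ of $C$, and we define $Q_c$ and $N_c$ by conjugation. We regard $\Sigma=W\Sigma^+$ as a subset of $\Delta$. A \emph{direction} in $hC$ is a symbol $\xi=h\lambda$ with $\lambda\in C$. The ray from $y$ asymptotic to $t\mapsto h(o+t\lambda)$ is denoted by $y+t\xi$.

A \emph{polyhedron} is a nonempty subset $Y\subset\CB$ whose intersection with each apartment is an intersection of closed half-spaces with linear parts in $\Psi$. It is closed and contains all points between two of its points, so it is convex. Let $Z(Y)\subset\Delta$ be the set of $c$ such that $y+t\xi\in Y$ for all $t\geq0$, where $y\in Y$ and $\xi$ is a direction in $c$. By convexity this does not depend on $y$. In an apartment containing $y$ and $c$, the recession cone of $Y$ is a closed union of cones of $\Sigma$. So the condition does not depend on $\xi$ and passes to faces. The set $Z(Y)$ is closed, since $y+t\,h\lambda$ is locally constant in $h$.

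\subsection{Compact open subgroups}
By Landvogt \cite[Theorem 2.2.1]{Lan}, there is an $H$-equivariant embedding $\iota$ of $\CB$ into the extended building of $G$ which maps $\BA$ affinely into the apartment of a maximal split torus $T\supset S$ of $G$. Its linear part is the inclusion of $\fa$ in $X_*(T)\otimes\BR$.

Take the common refinement of the facets of $\CB$, the preimages under $\iota$ of the facets for $G$, and the preimage of an $H$-invariant cubical tiling of the central factor of $\CB$. This is a locally finite decomposition of $\CB$ into relatively open convex polytopes, called \emph{cells}. There are finitely many $H$-orbits of cells, and the stabilizers are compact open. We decompose a polyhedron $Y$ into the faces of its intersections with the closed cells. Any locally finite polytopal subdivision will serve equally well.

Fix $m\geq1$. For $x\in\CB$, let $U_x\subset G$ be the Schneider--Stuhler group of level $m$ attached to the facet of $\iota(x)$. We need the following properties from \cite[Section I.2]{SS}.
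\begin{itemize}
\item[(U1)] One has $U_{hx}=hU_xh^{-1}$. The group $U_x=U_s$ depends only on the cell $s$ of $x$, and $U_s\subset U_u$ if $s$ is a face of $u$. As $m$ grows, the groups $U_x$ decrease and form a basis of neighborhoods of $1$.
\item[(U2)] For $x\in\BA$ and any system of positive roots of $T$, the group $U_x$ is the product of its intersections with the positive root groups, with $Z_G(T)$, and with the negative root groups. The middle factor is independent of $x$. The factor for a reduced root $\alpha$ is an increasing function of $\alpha(x)$, which exhausts the root group as $\alpha(x)\to+\infty$ and shrinks to $1$ as $\alpha(x)\to-\infty$.
\end{itemize}
In particular $U_x=(U_x\cap N_\lambda)(U_x\cap M_\lambda)(U_x\cap N_{-\lambda})$ for $x\in\BA$ and $\lambda\in\fa$. From now on $V\in\Rep(G)$ is admissible, and $e_x$ denotes averaging over $U_x$.

\begin{lem}\label{groups}
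\begin{enumerate}
\item If $z$ is between $y$ and $x$, then $U_z\subset U_xU_y$. Hence $e_xe_ze_y=e_xe_y$.
\item Let $Y$ be a polyhedron and $K\subset G$ a compact open subgroup. There is a bounded subset of $Y$ which contains, for every $x\in Y$, a point $z$ with $U_z\subset U_xK$.
\item Let $x\in\BA$ and $\lambda\in\fa$. The map $V^{U_x}\to V_{N_\lambda}$ has image $(V_{N_\lambda})^{U_x\cap M_\lambda}$, and its kernel consists of the vectors killed by $e_{x+t\lambda}$ for large $t$. For any $v\in V$ and large $t$, the image of $e_{x+t\lambda}v$ in $V_{N_\lambda}$ is the average over $U_x\cap M_\lambda$ of the image of $v$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that the points lie in $\BA$. For $\lambda=x-y$, (U2) gives $U_z\cap P_\lambda\subset U_x$ and $U_z\cap N_{-\lambda}\subset U_y$.

(2) Fix $y\in Y$, say in $\BA$, and shrink $K$ so that it is normalized by the compact stabilizer $H_y$. As $\CB=H_y\BA$, it suffices to find, for $x\in\BA$, a bounded $z$ between $y$ and $x$ with $U_z\subset U_xK$. Write $x-y=\sum t_i\lambda_i$ with $t_i\geq0$, where the $\lambda_i$ are the unit vectors on the extreme rays of one cone of $\Sigma$. For a large constant $R$, put
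\[z=y+\sum\min(t_i,R)\lambda_i,\qquad\lambda=x-z.\]
Then $z$ is between $y$ and $x$, and $U_z\cap P_\lambda\subset U_x$. If $\psi\in\Psi$ is negative on $\lambda$, then $\psi$ is non-positive on all $\lambda_i$, and $\psi(z-y)\leq R\psi(\lambda_i)<0$ for some $i$. So $U_z\cap N_{-\lambda}\subset K$ once $R$ is large, independently of $x$.

(3) The image is given by Jacquet's lemma \cite[Theorem 3.3.3]{Cas}. Along $x+t\lambda$, the three factors of the Iwahori decomposition respectively exhaust $N_\lambda$, stay constant, and shrink to $1$. This gives the other assertions.
\end{proof}

\subsection{A homotopy lemma}
Let $X$ be a polyhedron and $V'$ a vector space. Suppose we are given subspaces $\CN_x\subset V'$, constant on cells, with $\CN_s\subset\CN_u$ when $s$ is a face of $u$. The spaces $V'/\CN_x$ are the stalks of a quotient $\CG$ of the constant sheaf, and cellular cochains compute its cohomology on subcomplexes. A continuous map $f$ between closed subsets of $X$ is \emph{monotone} if $\CN_{f(x)}\subset\CN_x$ for all $x$. It gives a map $f^{-1}\CG\to\CG$, and hence acts on cohomology.

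Dually, let $J_x\subset V'$ be subspaces, constant on cells, with $J_u\subset J_s$ when $s$ is a face of $u$. They form a chain complex $C_*(X,J)=\bigoplus_sJ_s$ with an augmentation to $V'$. Its dual is the cochain complex for $\CN_x=J_x^\perp\subset V'^*$. Here monotone means $J_x\subset J_{f(x)}$.

\begin{lem}\label{homotopy}
Maps which are homotopic through monotone maps act in the same way on cohomology. In particular, let $X_1\subset X_2$ be subcomplexes, and suppose that $X_1$ contracts to a point inside $X_2$ through monotone maps. Then every cycle of the augmented complex $C_*(X_1,J)$, in degree $\geq0$, bounds in $X_2$.
\end{lem}
\begin{proof}
A monotone homotopy $f:X_1\times[0,1]\to X_2$ gives $f^{-1}\CG\to\mathrm{pr}^{-1}\CG$. Restriction to either end is inverse to the isomorphism $\RH^*(X_1,\CG)\cong\RH^*(X_1\times[0,1],\mathrm{pr}^{-1}\CG)$ of \cite[Section 2.7]{KS}. This proves the first assertion. In the second, it follows that the image of $\RH^*(X_2,\CG)\to\RH^*(X_1,\CG)$ consists of constant sections in degree $0$. Now dualize.
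\end{proof}

\section{Coefficient systems and the duality theorem}
Let $Y$ be a polyhedron and put $V(Y)=\sum_{x\in Y}V^{U_x}$. Let $C_*(Y)$ be the chain complex with coefficients $V^{U_s}$. The same spaces, with the maps $e_u:V^{U_s}\to V^{U_u}$, form a cochain complex. Inside it we consider
\begin{itemize}
\item the finitely supported cochains $C_c^*(Y)$;
\item the complex $\widetilde C^*(Y)$ of cochains $(\phi_u)$ for which there is a finite-dimensional $V'\subset V$ with $\phi_u\in e_uV'$ for all $u$.
\end{itemize}
For a cell $s$ of $Y$, let $\CF^s$ be the quotient of the constant sheaf $V^{U_s}$ with stalks $e_xV^{U_s}$.

\begin{prop}\label{acyclic}
The complexes $C_*(Y)$ and $\widetilde C^*(Y)$ are exact outside degree $0$, and the composite
\[\RH_0(C_*(Y))\longrightarrow V\longrightarrow\RH^0(\widetilde C^*(Y))\]
is bijective. Thus $C_*(Y)$ resolves $V(Y)$, and $V=V(Y)\oplus\bigcap_{x\in Y}\ker e_x$.
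\end{prop}
For convex subcomplexes of the building of $G$, the exactness of $C_*(Y)$ is due to \cite{MS}.
\begin{proof}
Consider the double complex $\bigoplus_sC^*(Y,\CF^s)$, with $s$ placed in degree $-\dim s$, and the natural maps
\[C_*(Y)\longrightarrow\bigoplus_sC^*(Y,\CF^s)\longrightarrow\widetilde C^*(Y).\]
The first complex lives in degrees $\leq0$ and the last in degrees $\geq0$. So it suffices to show that both maps are quasi-isomorphisms.

By Lemma \ref{groups}(1), the geodesic contraction of $Y$ to a point of $s$ is monotone for $\CF^s$. Hence $C^*(Y,\CF^s)$ resolves $V^{U_s}$, which settles the first map.

For the second, we show that $\bigoplus_sC^j(Y,\CF^s)$ resolves $\widetilde C^j(Y)$ for each $j$. If $K$ fixes $V'$ and $U_z\subset U_xK$, then $e_xV'=e_xe_zV'\subset e_xV^{U_z}$. So Lemma \ref{groups}(2) gives surjectivity of the augmentation. Next take a cycle of the augmented complex, involving only cells $s$ of a finite subcomplex $\Omega$. Its component at a $j$-cell $u$ is a cycle on $\Omega$ with coefficients $J_y=e_uV^{U_y}$. Pick $x\in u$, and let $z$ be given by Lemma \ref{groups}(2) for $K=\bigcap_{y\in\Omega}U_y$. For $y\in\Omega$ and $y'\in[y,z]$,
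\[U_{y'}\subset U_zU_y\subset U_xU_y.\]
Thus $e_xe_y=e_xe_{y'}e_y$ and $J_y\subset J_{y'}$. By Lemma \ref{homotopy}, the component bounds in a finite subcomplex which does not depend on $u$. These primitives together give a primitive of the cycle.
\end{proof}

Let $Z\subset\Delta$ be closed and stable under taking faces, and let $V'\subset V$ be a subspace. Define $\CA^k(Z,V')$ to be the space of families $(v_c\in V_{N_c})$, indexed by the $k$-dimensional cones $c\in Z$, which locally in $c$ are the images of a single vector of $V'$. These spaces form a complex, and $\CA(\Delta,V)=\CA(V)$. A vector which vanishes in $V_{N_c}$ also vanishes for nearby cones, by smoothness. So the stalk of $\CA^k(Z,V')$ at $c$ is the image of $V'$ in $V_{N_c}$.

\begin{thm}\label{poly}
For every polyhedron $Y$, the complexes $C_c^*(Y)$ and $\CA(Z(Y),V(Y))$ are quasi-isomorphic. For $Y=\CB$, they are isomorphic in the derived category of $\Rep(H)$.
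\end{thm}
\begin{proof}
Write $Z=Z(Y)$. For $C\in\Sigma^+$, put $Z_C=Z\cap H/Q_C$, and let $\Psi_C$ be the set of $\psi\in\Psi$ which are positive on $C$. Fix $y\in Y$. Let $Y_{C,n}$ be the largest subcomplex of $Y$ on which $\psi(\kappa(y,\cdot))\geq n$ for all $\psi\in\Psi_C$. The complex of germs
\[\CG_C^*(s)=\varinjlim_nC^*(Y_{C,n},\CF^s)\]
does not depend on $y$. It restricts to $\CG_{C'}^*(s)$ when $C$ is a face of $C'$, and $\CG^*_0(s)=C^*(Y,\CF^s)$. We construct quasi-isomorphisms of total complexes
\begin{equation}\label{zigzag}
C_c^*(Y)\xleftarrow{(1)}\bigoplus_sC_c^*(Y,\CF^s)\xrightarrow{(2)}\bigoplus_{s,C}\CG_C^*(s)\xleftarrow{(3)}\bigoplus_s\CA(Z,V^{U_s})\xrightarrow{(4)}\CA(Z,V(Y)),
\end{equation}
where $s$ has degree $-\dim s$ and $C$ has degree $\dim C$. The maps (1) and (4) are augmentations, and (2) is the inclusion into the term $C=0$.

\s\emph{Step 1.} Fix a cell $u$. The contraction of $Y$ to a point of $u$ is monotone for $J_x=e_uV^{U_x}$. So $C_*(Y,J)$ resolves $V^{U_u}$, and (1) is a quasi-isomorphism.

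\s\emph{Step 2.} For fixed $s$ and $j$, we show that
\[0\to C_c^j(Y,\CF^s)\to\CG^j_0(s)\to\bigoplus_{\dim C=1}\CG^j_C(s)\to\cdots\]
is exact. Its terms are modules over the ring of finite-valued functions on the set of $j$-cells. It suffices to localize at a maximal ideal, that is, to take germs along an ultrafilter $\mathfrak u$.

Along $\mathfrak u$, each function $\psi(\kappa(y,\cdot))$, evaluated at barycenters, tends to $+\infty$, stays bounded, or tends to $-\infty$. Assign to $\psi$ the sign $+$, $0$ or $-$ accordingly. These are the signs of a cone $C_{\mathfrak u}\in\Sigma^+$. Indeed, projecting $\kappa(y,\cdot)$ to the common kernel of the bounded forms changes it by a bounded amount, and produces vectors with these signs.

The localization of $\CG^j_C(s)$ equals that of $\CG_0^j(s)$ if $\Psi_C\subset\Psi_{C_{\mathfrak u}}$, which means that $C$ is a face of $C_{\mathfrak u}$. Otherwise it is zero. If $\mathfrak u$ is principal, then $C_{\mathfrak u}=0$ and exactness is clear. If not, $C_c^j$ localizes to zero, and $C_{\mathfrak u}\neq0$ since $\Psi$ spans. What remains is the augmented cochain complex, with constant coefficients, of a convex polytope, namely a cross-section of $\overline{C}_{\mathfrak u}$. It is exact.

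\s\emph{Step 3.} Fix $s$ and $C$, and choose $y\in s$ and $\lambda\in C$. For $t\geq0$ put
\[R_t=\{x\in Y\mid\psi(\kappa(y,x))\geq t\psi(\lambda)\text{ for all }\psi\in\Psi_C\},\qquad S_t=\{z\in Y\mid\kappa(y,z)=t\lambda\}.\]
The sets $R_t$ and $Y_{C,n}$ are mutually cofinal, so the cohomology of $\CG_C^*(s)$ is $\varinjlim\RH^*(R_t,\CF^s)$. The set $S_t$ is finite, by local finiteness of $\CB$.

Work in an apartment containing $y$ and $x$, with $x-y$ dominant. For $z$ between them, $z-y$ is dominant as well. So the only possible point of $S_t$ between $y$ and $x$ is $y+t\lambda$, and it is between them exactly when $x\in R_t$. Therefore $R_t$ is the disjoint union of the closed sets
\[R_{t,z}=\{x\in Y\mid z\text{ is between }y\text{ and }x\},\qquad z\in S_t.\]
If $x\in R_{t,z}$ and $x'\in[z,x]$, then $x'\in R_{t,z}$ and $x'$ is between $y$ and $x$. So $R_{t,z}$ contracts monotonically to $z$, and
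\[\RH^*(R_t,\CF^s)=\bigoplus_{z\in S_t}e_zV^{U_s},\quad\text{in degree }0.\]
The inverse limit of the $S_t$ is the space of rays of type $\lambda$ from $y$ in $Y$, which is $Z_C$. Given a section represented by $v\in V^{U_s}$ on $R_{t,z}$, let $v_c$ be the image of $v$ in $V_{N_c}$ for each $c$ whose ray passes through $z$. By Lemma \ref{groups}(3), this defines a surjection from $\varinjlim\RH^0(R_t,\CF^s)$ onto the $C$-component of $\CA(Z,V^{U_s})$. It is injective. Indeed, if a section stays nonzero at some point of every $S_t$, then by finiteness it stays nonzero along a whole ray, and the corresponding $v_c$ is nonzero.

This isomorphism can be described without $y$ and $\lambda$. In any apartment containing $s$ and $c$, the germ is given by $x\mapsto e_xv$, with $v$ lifting $v_c$, at all $x\in Y$ where the forms in $\Psi$ positive on $c$ are sufficiently large. This description shows that it commutes with passing to a face of $s$, with passing from $c$ to a cone having $c$ as a face, and with $H$ when $Y=\CB$. Its inverse is the quasi-isomorphism (3).

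\s\emph{Step 4.} We check (4) on the stalk at $c\in Z$. After translating $Y$, we may assume $c\in\Sigma^+$. Let $J_x$ be the image of $V^{U_x}$ in $V_{N_c}$. We must show that $C_*(Y,J)$ resolves $\sum_xJ_x$.

Let $\CB_c\subset\CB$ be the building of $L_c$, put $Y_c=Y\cap\CB_c$, and let $\xi$ be a direction in $c$. By Lemma \ref{groups}(3), applied in an apartment containing the ray, $J_{x+t\xi}=J_x$. Each closed cell lies in $n\BA'$ for some $n\in N'_c$ and some apartment $\BA'$ of $\CB_c$, so it flows into $\CB_c$ in bounded time. Choose a continuous function $t(x)\geq0$ with $x+t(x)\xi\in\CB_c$. The flow preserves $Y$ and $Y_c$. Hence $x\mapsto x+t(x)\xi$ is a monotone homotopy inverse to $Y_c\subset Y$, and $C_*(Y_c,J)\to C_*(Y,J)$ is a quasi-isomorphism.

On $Y_c$ we have $J_x=(V_{N_c})^{U_x\cap M_c}$. The groups $U_x\cap M_c$ satisfy (U1) and (U2) for the pair $L_c\subset M_c$, and these are the only properties used in Proposition \ref{acyclic}. That proposition, applied to the admissible representation $V_{N_c}$, finishes this step.

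\s\emph{Smoothness.} Let $Y=\CB$. All maps in \eqref{zigzag} are $H$-equivariant, and all complexes but the middle one are smooth. The algebra $\mathcal H=C_c^\infty(H)$ acts on the middle one by integrating cochains componentwise. The maps (2) and (3) are $\mathcal H$-linear, because their images consist of germs of cochains fixed by an open subgroup. Applying the exact functor $X\mapsto\mathcal HX$ gives a chain of quasi-isomorphisms in $\Rep(H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $V=\pi^\vee$. Using the groups of level $m$, set $\pi_m=\pi(\CB)$ and $\CA_m=\CA(\Delta,V(\CB))$. They increase to $\pi$ and $\CA(V)$. By Proposition \ref{acyclic}, $\pi_m$ is a direct summand of $\pi|_H$, resolved by the chain complex of $\pi$ on $\CB$. Each term of that complex is a finite sum of representations compactly induced from finite-dimensional representations of compact open subgroups. So the terms are finitely generated and projective. Applying $\Hom_H(-,C_c^\infty(H))$ gives the complex $C_c^*(\CB)$ for $V$, and Theorem \ref{poly} yields $\BD(\pi_m)\cong\CA_m$.

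It remains to split off $\CA_m$. Write $V=V(\CB)\oplus V^\circ$ with $V^\circ=\bigcap_x\ker e_x$. By Step 4, the image of $V(\CB)$ in $V_{N_C}$ is the sum of the spaces of $(U_x\cap M_C)$-invariants, for $x\in\CB_C$. By Lemma \ref{groups}(3), the image of $V^\circ$ is killed by averaging over each of these groups. The two images meet trivially by Proposition \ref{acyclic} for $L_C\subset M_C$. Hence $\CA(V)=\CA_m\oplus\CA(\Delta,V^\circ)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conseq}]
As $\pi_m$ has a finite resolution by finitely generated projectives,
\begin{equation}\label{ext}
\Ext^i_H(\pi_m,\tau)=\RH^i(\CA_m\otimes_H^L\tau)\qquad\text{for all }\tau\in\Rep(H).
\end{equation}
These spaces are finite-dimensional for admissible $\tau$. Since $\pi|_H\cong\bigoplus_m\pi_m/\pi_{m-1}$ (with $\pi_0=0$), and likewise for $\CA(\pi^\vee)$, each quantity in the corollary is the supremum over $m$ of its analogue at level $m$.

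Let $i$ be the top degree in which $\CA_m$ has cohomology. By \eqref{ext}, $\pi_m$ has projective dimension at most $i$. The module $\RH^i(\CA_m)$ is finitely generated, so it has an irreducible quotient $\tau'$, and $\Ext_H^i(\pi_m,\tau'^\vee)=(\RH^i(\CA_m)\otimes\tau'^\vee)_H\neq0$. This proves (1). Part (2) follows from \eqref{ext}, the filtration of $\CA(\pi^\vee)$ by degree, and Shapiro's lemma.

For (3), put $d=d(\tau)$. By \cite[Theorems 1 and 2]{NP}, for every $X\in\Rep(H)$ one has $\Ext_H^i(\tau,X)=0$ for $i>d$, and there is a non-degenerate pairing
\begin{equation}\label{NP}
\Hom_H(\tau,X)\times\Ext_H^d(X,D(\tau))\longrightarrow\BC.
\end{equation}
Repeat the argument for (1) in the Bernstein component of $D(\tau)^\vee$. There $d(\tau')=d$ and $\Ext_H^i(\pi_m,\tau'^\vee)=\Ext_H^i(\tau',\pi_m^\vee)$, so this component of $\CA_m$ has no cohomology above degree $d$. Hence $\Ext_H^d(\pi_m,D(\tau))=(\RH^d(\CA_m)\otimes D(\tau))_H$. Now apply \eqref{NP}.
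\end{proof}

\section{Projective restrictions}
\subsection{Exponents}
For a character $\chi$ of a split torus, define $\re\chi$ by $|\chi(\lambda(\varpi))|=q^{-\pair{\re\chi,\lambda}}$. For $\lambda\in\fa$, let $S_\lambda$ be the largest subtorus of $S$ which is central in $M_\lambda$. Then $\lambda\in X_*(S_\lambda)\otimes\BR$. For $V\in\Rep(G)$ of finite length, put
\[\gamma_V(\lambda)=\min\{\pair{\re\chi,\lambda}\mid\chi\text{ is an exponent of }S_\lambda\text{ in }V_{N_\lambda}\}\in\BR\cup\{\infty\}.\]
For $\tau\in\Rep(H)$ of finite length, define $\gamma_\tau$ in the same way using $\tau_{N'_\lambda}$. On each cone of $\Sigma$, such a function is the minimum of finitely many linear forms. By transitivity of Jacquet functors, each of these forms is at least $\gamma$ on the closure of the cone. In particular $\gamma$ is lower semicontinuous.

We use two facts from \cite[Section 4]{Cas}.
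\begin{itemize}
\item If $\lambda$ is a cocharacter and $\chi$ is an exponent in $V_{N_\lambda}$, then some matrix coefficient of $V$ takes the value $\chi(\lambda(\varpi))^n$ at $\lambda(\varpi)^n$ for all large $n$.
\item If $V$ is tempered, then $\gamma_V\geq\varrho_G$. If $V$ is square-integrable, the inequality is strict at every $\lambda$ which is not central in $G$.
\end{itemize}

\subsection{Antidominant twists}
Fix a finite $W$-stable spanning set $\Lambda=-\Lambda\subset\fa$, and put $\|\lambda\|=\max_{\mu\in\Lambda}\pair{\mu,\lambda}$.

\begin{prop}\label{ball}
Let $\nu\in\fa$ and $\epsilon>0$. Assume that $\Psi$ contains the nonzero elements of $W\nu$ and of $W\nu+\epsilon\Lambda$. Then there is a closed $Q_\nu$-stable subset $Z\subset\Delta$, stable under taking faces, such that
\begin{enumerate}
\item $\pair{\nu,\lambda}<\epsilon\|\lambda\|$ whenever $\lambda\in c$ with $c\in\Sigma\setminus Z$;
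\item $\CA(Z,V)$ is exact in positive degrees.
\end{enumerate}
\end{prop}
\begin{proof}
For $h\in H$ and $\mu\in\fa$, let $b_{h\mu}$ be the Busemann function of the direction $h\mu$, scaled to have gradient $-\mu$ on $h\BA$ and normalized by $b_{h\mu}(o)=0$. It is convex, and it is affine with gradient in $-W\mu$ on each chamber. So on each apartment it is a maximum of affine functions with gradients in $-W\mu$. This gradient bound, together with an apartment containing $o$ and $x$, shows that
\[f(x):=\|\kappa(o,x)\|=\sup_{h\in H,\ \mu\in\Lambda}b_{h\mu}(x).\]
It follows that, for $R\geq0$ and $n\in\BZ$, the sets
\[Y=\{b_\nu+\epsilon f\leq R\},\qquad Y_n=Y\cap\{b_\nu\leq-n\}\]
are polyhedra, except that $Y_n$ may be empty. Subdivide $Y$ so that all $Y_n$ are subcomplexes.

Put $Z=Z(Y)$. By convexity, it consists of the cones along whose directions $b_\nu+\epsilon f$ has asymptotic slope $\leq0$. So $Z$ does not depend on $R$. It is $Q_\nu$-stable, because an element of $Q_\nu$ changes $b_\nu+\epsilon f$ by a bounded function. The slope along $\lambda\in\fa$ is $-\pair{\nu,\lambda}+\epsilon\|\lambda\|$, which gives (1).

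The sets $Y\setminus Y_n$ are bounded and exhaust $Y$. Hence
\[C_c^*(Y)=\bigcup_n\ker\left(\widetilde C^*(Y)\to\widetilde C^*(Y_n)\right).\]
The restriction maps are surjective. By Proposition \ref{acyclic}, source and target have cohomology only in degree $0$, and $V$ surjects onto both groups $\RH^0$. So the kernels are exact in positive degrees. By Theorem \ref{poly}, the same holds for $\CA(Z,V(Y))$. Letting the level $m$ tend to infinity gives (2).
\end{proof}

\begin{thm}\label{twist}
Let $Q\supset S$ be a parabolic subgroup of $H$ with Levi factor $L\supset S$. Let $\pi\in\Rep(G)$ and $\sigma\in\Rep(L)$ have finite length, put $\tau_1=I_Q^H\sigma$, and assume that
\begin{equation}\label{decay}
\gamma_{\pi^\vee}+\gamma_{\tau_1}>2\varrho_H\quad\text{on }\fa\setminus\{0\}.
\end{equation}
Let $\chi$ be a positive character of $L$ which is antidominant, in the sense that $Q\subset Q_\nu$ for $\nu=-\re(\chi|_S)$. Then
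\[\Ext_H^i(\pi,I_Q^H(\sigma\chi))=0\qquad\text{for all }i>0.\]
\end{thm}
\begin{proof}
Put $V=\pi^\vee$ and $\tau=I_Q^H(\sigma\chi)$. By homogeneity and semicontinuity, $\gamma_V+\gamma_{\tau_1}-2\varrho_H\geq\epsilon\|\cdot\|$ for some $\epsilon>0$. Enlarge $\Psi$ and take $Z$ as in Proposition \ref{ball}. There is a surjection of complexes
\[\CA(V)\otimes\tau=I_Q^H(\CA(V)\otimes\sigma\chi)\longrightarrow I_Q^H(\CA(Z,V)\otimes\sigma\chi).\]
The target has cohomology only in degree $0$, so its derived coinvariants vanish in positive degrees. By Corollary \ref{conseq}(2), it suffices to show that every term of the kernel has zero $H$-homology.

By the Bruhat decomposition, each $Q$-orbit in $\Delta\setminus Z$ contains a cone $c\in\Sigma$. The terms of the kernel therefore have finite filtrations with graded pieces $\Ind_{Q_c}^H(V_{N_c}\otimes\tau_c)$, where $c\in\Sigma\setminus Z$ and $\tau_c$ is the space of compactly supported sections of $\tau$ on the orbit $Q_cQ/Q$. The homology of such a piece is
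\[\RH_*\left(L_c,V_{N_c}\otimes(\tau_c)_{N'_c}\otimes\delta_{Q_c}^{-1}\right).\]
Let $\lambda\in c$. By the geometric lemma \cite{BZ}, each exponent of $S_\lambda$ in $(\tau_c)_{N'_c}$ is $\chi$ times an exponent in $(\tau_1)_{N_c'}$. So every exponent $\theta$ of the coefficient module satisfies
\[\pair{\re\theta,\lambda}\geq\epsilon\|\lambda\|-\pair{\nu,\lambda}>0.\]
Thus no exponent of the central torus $S_\lambda\subset L_c$ is trivial, and the homology vanishes.
\end{proof}

\subsection{Irreducible representations as antidominant twists}
For a Levi subgroup $L\supset S$ of $H$, let $W_L$ be its Weyl group and $\fa_L\subset\fa$ the fixed space of $W_L$. Let $\CP_L$ be the Minkowski sum of the segments $[-\beta/2,\beta/2]$, over the positive roots $\beta$ of $L$ counted with multiplicity. Its support function is $\varrho_L$. The face of $\CP_H$ on which $\pair{\nu,\cdot}$ is maximal is $\rho_{Q_\nu}+\CP_{L_\nu}$.

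Let $\tau\in\Rep(H)$ be irreducible with cuspidal support $(L_0,\sigma_0)$. We call the real part $\mu\in\fa_{L_0}$ of the central character of $\sigma_0$ the \emph{cuspidal exponent} of $\tau$. It is well defined up to $W$. For a reduced root $\alpha\in\fa_{L_0}$ of the split center of $L_0$, let $L^\alpha$ be the corresponding Levi subgroup, in which $L_0$ has corank one. Let $\rho^\alpha\in\BR_{>0}\alpha$ be the half sum of the roots in its unipotent subgroup $N^\alpha$. Call $\alpha$ \emph{reducible} if $\sigma_0$ induces reducibly to $L^\alpha$.

\begin{lem}\label{rankone}
\begin{enumerate}
\item If $\alpha$ is reducible, then $\pair{\mu,\alpha}\leq\pair{\rho^\alpha,\alpha}$. In case of equality, the representation of $L^\alpha$ induced from $\sigma_0$ on $L_0N^{-\alpha}$ has a nonzero subrepresentation on which $N^\alpha$ and $N^{-\alpha}$ act trivially.
\item Let $Q_0$ be a parabolic subgroup with Levi factor $L_0$ for which $\alpha$ is positive. Then $\pair{\rho_{Q_0},\alpha}\geq\pair{\rho^\alpha,\alpha}$, with equality only if $\alpha$ is simple for $Q_0$.
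\item Let $Q$ be a parabolic subgroup with Levi factor $L\supset L_0$. Assume that $\mathrm{Stab}_W(\mu)\subset W_L$ and that no root outside $L$ is reducible. Then $\tau\cong I_{\bar Q}^H\sigma'$ for an irreducible $\sigma'$ with cuspidal support $(L_0,\sigma_0)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The inequality is due to Silberger \cite{Sil80}. We recall the argument in order to treat equality. Suppose $\pair{\mu,\alpha}\geq\pair{\rho^\alpha,\alpha}$, and twist by a positive character of $L^\alpha$ so that $\mu\in\BR\alpha$. By \cite[Section 5.4]{Sil79} and \cite[Section 1]{Sil80}, a positive reducibility point is unique and is the end of a complementary series. So all irreducible subquotients are unitary. An irreducible subrepresentation has an exponent of real part $\mu-\rho^\alpha$ along $N^{-\alpha}$. Hence, for a cocharacter $\lambda\in\BR_{<0}\alpha$, one of its coefficients has absolute value $q^{n|\pair{\mu-\rho^\alpha,\lambda}|}$ at $\lambda(\varpi)^n$ for large $n$. Boundedness forces $\mu=\rho^\alpha$. The coefficient then does not tend to zero on the simple factor of $L^\alpha$ containing $N^{\pm\alpha}$. By the Howe--Moore theorem \cite{HM}, these groups act trivially.

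(2) Write $Q_0=Q_\lambda$, where $\lambda=\lambda'+t\alpha$ with $\lambda'\in\fa_{L^\alpha}$ and $t>0$. Then $2\pair{\rho_{Q_0},\alpha}=\sum_{\beta(\lambda)>0}\pair{\beta,\alpha}$, where $\beta$ runs over the roots of $S$ with multiplicity. Group the roots by their restriction to $\fa_{L^\alpha}$. The class of zero contributes $2\pair{\rho^\alpha,\alpha}$. Any other class is the set of weights of an $L^\alpha$-module, so $\pair{\beta,\alpha}$ sums to zero over it. Within the class, $\beta(\lambda)$ is an increasing function of $\pair{\beta,\alpha}$. So its contribution is non-negative, and it vanishes only if $\beta(\lambda)$ has constant sign on the class. That sign is then the sign of the average $\beta(\lambda')$. In case of equality, $\lambda'$ thus lies in the closure of the chamber of $\lambda$ and on no wall other than $\ker\alpha$. Hence $\alpha$ is simple.

(3) Any irreducible $\tau'$ with cuspidal support $(L_0,\sigma_0)$ embeds in $I_{Q_0}^H\sigma_0$ for some $Q_0$ with Levi factor $L_0$. Let $Q_1\subset\bar Q$ be the parabolic subgroup with $Q_1\cap L=Q_0\cap L$. A minimal gallery from $Q_0$ to $Q_1$ crosses only walls of roots outside $L$. At each such wall, the two corank one induced representations are irreducible and hence isomorphic. So $I_{Q_0}^H\sigma_0\cong I_{Q_1}^H\sigma_0$. Therefore $\tau'$ embeds in $I_{\bar Q}^H\sigma'$ for an irreducible $\sigma'$ with cuspidal support $(L_0,\sigma_0)$. In particular, the normalized Jacquet module of $\tau'$ along $\bar Q$ has a constituent with cuspidal exponent in $W_L\mu$. This applies to every constituent of $I_{\bar Q}^H\sigma'$. On the other hand, by the geometric lemma and the assumption on the stabilizer, the Jacquet module of $I_{\bar Q}^H\sigma'$ has exactly one such constituent. So $I_{\bar Q}^H\sigma'$ is irreducible.
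\end{proof}

\begin{prop}\label{irr}
Let $\tau\in\Rep(H)$ be irreducible.
\begin{enumerate}
\item One can write $\tau\cong I_Q^H(\sigma\chi)$, where $Q$ has Levi factor $L$, the representation $\sigma$ is irreducible with cuspidal exponent in $\CP_L$, and $\chi$ is positive and antidominant.
\item Assume that $H$ is simple. Then one can take $Q\neq H$, or the cuspidal exponent of $\tau$ lies in the interior of $\CP_H$, or $\tau$ is a twist of a generalized Steinberg representation by a character.
\end{enumerate}
\end{prop}
\begin{proof}
We first record an inequality. Let $Q$ have Levi factor $L\supset L_0$, and let $\alpha$ be a reduced root in its unipotent radical. The minimum of $\pair{\cdot,\alpha}$ on $\rho_Q+\CP_L$ is attained at $\rho_{Q_0}$, where $Q_0\subset Q$ has Levi factor $L_0$ and $-\alpha$ is dominant for $Q_0\cap L$. By Lemma \ref{rankone}(2),
\begin{equation}\label{face}
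\pair{\mu_0,\alpha}\geq\pair{\rho^\alpha,\alpha}\qquad\text{for all }\mu_0\in\rho_Q+\CP_L.
\end{equation}

(1) Let $\mu_0$ be the point of $\CP_H$ nearest to $\mu$. Put $\nu=\mu-\mu_0$, $Q=Q_\nu$ and $L=L_\nu$. Then $\mu_0\in\rho_Q+\CP_L$. The stabilizer of $\mu$ fixes $\nu$, so it lies in $W_L$, and $L_0\subset L$. By \eqref{face}, $\pair{\mu,\alpha}>\pair{\rho^\alpha,\alpha}$ for all $\alpha$ in the unipotent radical of $Q$. By Lemma \ref{rankone}(1) and (3), $\tau\cong I_{\bar Q}^H\sigma'$. Write $\sigma'=\sigma\chi$ with $\re\chi=\rho_Q+\nu$. Then $\chi$ is antidominant for $\bar Q$, and $\sigma$ has cuspidal exponent $\mu_0-\rho_Q\in\CP_L$.

(2) If $\mu\notin\CP_H$, the parabolic subgroup just found is proper. So assume that $\mu$ lies in the relative interior of a proper face $\rho_Q+\CP_L$. Its stabilizer fixes the center $\rho_Q$ of the face, so it lies in $W_L$, and $L_0\subset L$. Fix $Q_0\subset Q$ with Levi factor $L_0$, and let $\Pi$ be its set of simple roots.

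Let $\alpha$ be a reducible root in the unipotent radical of $Q$. By Lemma \ref{rankone}(1), equality holds in \eqref{face} at the interior point $\mu$, and hence on the whole face. So $\alpha$ is orthogonal to the roots of $L$, and $\alpha\in\Pi$ by Lemma \ref{rankone}(2). Let $\Pi'\subset\Pi$ consist of the simple roots which lie in $L$ or are reducible.

If $\Pi'\neq\Pi$, it defines a proper parabolic subgroup $Q'\supset Q$, with Levi factor $L'$, to which Lemma \ref{rankone}(3) applies. Since $\mu\in\rho_{Q'}+\CP_{L'}$, we conclude as in (1), with $\re\chi=\rho_{Q'}$.

Suppose $\Pi'=\Pi$. The basis dual to $\Pi$ consists of fundamental coweights of an irreducible root system, which have positive inner products. So $\Pi$ is not a union of two nonempty orthogonal subsets. Hence $L=L_0$, $\mu=\rho_{Q_0}$, and every simple root is reducible, with equality in Lemma \ref{rankone}(1). As $\mathrm{Stab}_W(\mu)=W_{L_0}$, the representation $I_{\bar Q_0}^H\sigma_0$ has a unique irreducible subrepresentation $\omega$. By Lemma \ref{rankone}(1) and induction in stages, the functions in $\omega$ are left invariant under $N^\alpha$ for every $\alpha\in\Pi$. They are also left invariant under the unipotent radical of $\bar Q_0$.

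The subgroup generated by these groups is normalized by $L_0$ and generates $H$ together with $L_0$. So it is normal, and it acts trivially on $\omega$. A non-central normal subgroup of the simple $p$-adic group $H$ contains the image of its simply connected cover, so it has abelian quotient \cite[Section 7.2]{PR}. Thus $\omega$ is a character. Then the supercuspidal representation $\sigma_0=\omega\delta_{Q_0}^{1/2}$ is one-dimensional, so $Q_0$ is minimal. Hence $\tau$ is a constituent of $\omega\otimes C^\infty(H/\bar Q_0)$. These constituents are the twists by $\omega$ of the generalized Steinberg representations \cite[Chapter X, Section 4]{BW}.
\end{proof}

If $\sigma$ has cuspidal exponent $\mu\in\CP_L$, the geometric lemma gives
\begin{equation}\label{bounded}
\gamma_{I_Q^H\sigma}(\lambda)\geq\varrho_H(\lambda)+\min_{w\in W}\pair{w\mu,\lambda}\geq\varrho_H(\lambda)-\max_{w\in W}\varrho_L(w\lambda)\geq0.
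\end{equation}
Suppose that $H$ is simple and $\lambda\neq0$. If $L\neq H$, the last inequality is strict, because the roots outside $L$ span $\fa$. If $L=H$ and $\mu$ is interior to $\CP_H$, the middle inequality is strict.

\subsection{Proofs of the projectivity theorems}
\begin{thm}\label{proj2}
Let $\pi\in\Rep(G)$ have finite length. If $\gamma_{\pi^\vee}>2\varrho_H$ on $\fa\setminus\{0\}$, then $\pi|_H$ is projective. This inequality holds if the matrix coefficients of $\pi$ are integrable over $H$.
\end{thm}
\begin{proof}
By Proposition \ref{irr}(1), \eqref{bounded} and Theorem \ref{twist}, $\Ext^i_H(\pi,\tau)=0$ for all $i>0$ and all irreducible $\tau$. So $\pi|_H$ is projective by Corollary \ref{conseq}(1).

Suppose that the coefficients of $\pi$, and hence those of $\pi^\vee$, are integrable over $H$. Let $\lambda\neq0$ be a cocharacter and $K\subset H$ a small compact open subgroup. The double cosets $K\lambda(\varpi)^nK$, $n\geq0$, are disjoint, with volumes comparable to $q^{2n\varrho_H(\lambda)}$. Hence $\gamma_{\pi^\vee}(\lambda)>2\varrho_H(\lambda)$. Choose $\Psi$ rational. Each linear form defining $\gamma_{\pi^\vee}$ on a cone then exceeds $2\varrho_H$ on the extreme rays, and so on the whole cone.
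\end{proof}

The three examples after Theorem \ref{proj} satisfy this inequality, by Casselman's criteria for the first two and by the Howe--Moore theorem for the third.

\begin{proof}[Proof of Theorem \ref{temp}]
We have $\gamma_{\pi^\vee}\geq\varrho_G\geq2\varrho_H$. So \eqref{decay} holds whenever $\gamma_{\tau_1}>0$ away from $0$. Part (1) now follows from Proposition \ref{irr}(2), the strict cases of \eqref{bounded}, and Theorem \ref{twist}.

For (2), put $k=k(Q)$ and recall the exact sequence \cite{Orl}
\[0\to\omega\to I^1\to\cdots\to I^k\to\omega\otimes v_Q\to0,\qquad I^j=\bigoplus_{Q'\supset Q,\ k(Q')=j}\omega\otimes C^\infty(H/Q').\]
Each summand of $I^j$ is $I_{Q'}^H(\omega\delta_{Q'}^{-1/2})$ with $Q'$ proper. The character $\delta_{Q'}^{-1/2}$ is antidominant, and the restriction of $\omega$ to the Levi factor $L'$ has cuspidal exponent a vertex of $\CP_{L'}$. So $\Ext_H^i(\pi,I^j)=0$ for $i>0$ by Theorem \ref{twist}. Dimension shifting gives (2).

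For (3), let $r$ be the split rank of $H$, and let $\tau\subset\pi|_H$ be non-supercuspidal. Then $d(\tau)>0$, and $\Ext_H^{d(\tau)}(\pi,D(\tau))\neq0$ by \eqref{NP}. By (1), $D(\tau)=\omega\otimes v_Q$, so $d(\tau)=r$. By (2), $\Ext_H^{r+k(Q)}(\pi,\omega)\neq0$. Since $\CA(\pi^\vee)$ vanishes above degree $r$, this forces $k(Q)=0$. Thus $\tau=D(\omega)=\omega\otimes\St$.
\end{proof}

\section{The Galois case}
Let $G=H(E)$. Every weight of $S$ occurs twice as often in $\mathrm{Lie}(G)$ as in $\mathrm{Lie}(H)$, so $\varrho_G=2\varrho_H$. The same equality holds for $\SL_n(F)\subset\GL_n(E)$.

\begin{proof}[Proof of Theorem \ref{galois}]
For $H$ semisimple and $\pi$ square-integrable, $\gamma_{\pi^\vee}>\varrho_G$ on $\fa\setminus\{0\}$, and Theorem \ref{proj2} applies. In the same way, a square-integrable representation $\pi$ of $\GL_n(E)$ is projective over $\SL_n(F)$. On representations with the central character of $\pi$, the functor $\Hom_{\GL_n(F)}(\pi,-)$ is obtained from $\Hom_{\SL_n(F)}(\pi,-)$ by taking invariants under the finite group $\GL_n(F)/F^\times\SL_n(F)$. So it is exact. This proves (1).

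For (2), the restriction of $\tau$ to $\SL_n(F)$ is a finite sum of non-supercuspidal irreducible representations. If $\tau\subset\pi$, they are all Steinberg by Theorem \ref{temp}(3). Hence $\tau=(\omega\circ\det)\otimes\St$. After twisting $\pi$ by an extension of $\omega^{-1}$ to $E^\times$, we may assume $\omega=1$. By \cite[Corollary 1.3]{CF}, $\Hom_{\GL_n(F)}(\St,\pi)$ has dimension at most one, and it is nonzero exactly when $\pi$ is induced from distinct characters trivial on $F^\times$.
\end{proof}

\section{The diagonal case}
Let $H$ be embedded diagonally in $G=H^l$, so that $\varrho_G=l\varrho_H$.

\begin{proof}[Proof of Theorem \ref{diag}]
The function $\gamma$ of an outer tensor product is the sum of those of its factors. So (1) follows from Theorem \ref{proj2}. Part (2) follows from Theorem \ref{temp} and the adjunction
\[\Ext_H^j(\pi_1\otimes\pi_2,\omega)\cong\Ext_H^j(\pi_1,\omega\otimes\pi_2^\vee).\]
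For (3), Theorem \ref{temp}(3) reduces us to $\tau=\omega\otimes\St$. By \eqref{NP}, its multiplicity is $\dim\Ext_H^r(\pi_1,\omega\otimes\pi_2^\vee)$. By the duality theorem of \cite{NP} for $\pi_1$, this group vanishes if $d(\pi_1)<r$, and otherwise it is dual to $\Hom_H(\omega\otimes\pi_2^\vee,D(\pi_1))$.
\end{proof}

\begin{remark}
Let $\pi_1$ be irreducibly induced from an irreducible unitary representation of a minimal Levi subgroup. Then $D(\pi_1)\cong\pi_1$, so $\pi_1\otimes\pi_1^\vee$ contains $\St$ and has projective dimension $r$. Hence the strict inequality in Theorem \ref{proj2} cannot be replaced by a weak one.
\end{remark}

\end{document}
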